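\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dv}{\,\mathrm{dv}}
\newcommand{\da}{\,\mathrm{da}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[Stationary isothermic surfaces in $\sss^n$]{Stationary isothermic surfaces in $\sss^n$\\ are isoparametric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the domains of $\sss^n$, $n\ge2$, with connected $C^2$ boundary whose heat flow has a stationary isothermic surface. The solution of the heat equation on $\sss^n$ with initial datum $\chi_\Omega$ is constant, at each time, on some fixed piece of hypersurface if and only if $\partial\Omega$ is isoparametric. We also determine all uniformly dense open sets of class $C^2$, with any number of boundary components, and we solve the spherical version of Cimmino's bisection problem in every dimension.

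These statements fail for singular boundaries, even on their regular part, and the proof is global. It combines a reflection law for normal geodesics, the rigidity of exact Lagrangian submanifolds of cotangent bundles, and the absence of non-real zeros of a certain polynomial along complexified normal geodesics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\ge2$ and an open set $\Omega$ of class $C^2$, with non-empty boundary, in the unit sphere $\sss^n\subset\rr^{n+1}$. Let $v=v(x,t)$ solve
\begin{equation}\label{heat}
v_t=\Delta v\ \text{ in }\sss^n\times(0,+\infty),\qquad v=\chi_\Omega\ \text{ on }\sss^n\times\{0\}.
\end{equation}
A non-empty $C^1$ hypersurface $G\subset\sss^n$, not necessarily closed and possibly very small, is a \emph{stationary isothermic surface} of $v$ if, for some function $a$,
\begin{equation}\label{stationary}
v(x,t)=a(t)\qquad\text{whenever }x\in G\text{ and }t>0.
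\end{equation}
Equivalently, for every $r>0$ the volume $|\Omega\cap B_r(x)|$ is independent of $x\in G$ (Lemma \ref{l_equiv}). If this holds with $G=\partial\Omega$, we call $\Omega$ \emph{uniformly dense}. If in addition $a\equiv\frac12$, so that $\partial\Omega$ bisects every ball centred on it, then $\Omega$ has the \emph{$\frac12$-property}.

The study of such sets began with G. Cimmino \cite{Ci32}, who asked which surfaces of $\rr^3$ have this bisection property. J. C. C. Nitsche \cite{Ni95} showed that they are the plane and the helicoid. After the Matzoh ball soup theorem \cite{MS02} for the Dirichlet problem, R. Magnanini, J. Prajapat and S. Sakaguchi \cite{MPS06} posed the general problem of classifying the Euclidean domains for which the Cauchy problem has a stationary isothermic surface. For bounded domains they obtained spheres, and unbounded domains of $\rr^3$ were studied further in \cite{MPSS16}. These works use the density $|\Omega\cap B_r(x)|$ only for the smallest relevant radii. The authors of \cite{MPSS16} expected that a classification in general dimension would require all radii.

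On the sphere the answer has been known only under restrictions. A. Bisterzo and S. Sakaguchi \cite{BS26} consider a stationary isothermic interface $\partial\Omega$ between two conducting phases. They prove that $\Omega$ is a geodesic ball if $\partial\Omega$ lies in an open hemisphere, or if $n=2$ and $\Omega$ is simply connected. Their proof goes through an elliptic problem in which the conductivities no longer appear, so it applies also to the homogeneous conductor \eqref{heat}, which is our subject. For $n=3$, A. Bisterzo and A. Savo \cite{BSv25} prove that the $\frac12$-property singles out the equator and the Clifford torus.

In general the natural candidates are the \emph{isoparametric} hypersurfaces, those with constant principal curvatures. We recall their description by H. F. M\"unzner \cite{Mu80}; see also \cite[Chapter 3]{CR15}. A compact connected isoparametric hypersurface has $g\in\{1,2,3,4,6\}$ distinct principal curvatures, whose multiplicities alternate between two positive integers $m_1,m_2$, equal if $g$ is odd. It is a level $\{F=s\}$, $|s|<1$, of the restriction $F:\sss^n\to[-1,1]$ of a homogeneous \emph{Cartan--M\"unzner polynomial} of degree $g$, and
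\begin{equation}\label{CM}
|\nabla F|^2=g^2(1-F^2),\qquad \Delta F=g^2\big(D-(M+1)F\big),
\end{equation}
where $M=\frac12(m_1+m_2)$ and $D=\frac12(m_2-m_1)$. The levels $\{F=s\}$ with $|s|<1$, called \emph{leaves}, are connected and are exactly the parallel hypersurfaces. There are infinitely many inhomogeneous examples. A. Savo \cite{Sa16} showed that isoparametric hypersurfaces are characterized by a different overdetermined problem, in which both the temperature and the heat flux are constant along the boundary.

Our main result solves the classification problem on the sphere. Nothing is assumed about the dimension, the size of $\Omega$, the topological type of its connected boundary, or the position of $G$.

\begin{theorem}\label{t_main}
Let $\Omega\subset\sss^n$ be a domain of class $C^2$ with connected boundary. The solution $v$ of \eqref{heat} has a stationary isothermic surface if and only if $\partial\Omega$ is isoparametric. In that case the stationary isothermic surfaces are exactly the non-empty open subsets of the leaves.
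\end{theorem}

If the whole boundary is stationary isothermic, connectedness can be dropped.

\begin{theorem}\label{t_dense}
An open set $\Omega\subset\sss^n$ of class $C^2$ is uniformly dense if and only if, for some Cartan--M\"unzner polynomial $F$, one of $\Omega$ and $\sss^n\setminus\overline\Omega$ is
\begin{itemize}
\item[(i)] $\{F>s\}$ with $|s|<1$, or
\item[(ii)] $\{|F|<s\}$ with $0<s<1$, where $m_1=m_2$.
\end{itemize}
\end{theorem}

The last theorem answers Cimmino's question in all spheres, and for Euclidean cones with an isolated singularity.

\begin{theorem}\label{t_half}
Let $\Omega\subset\sss^n$ be an open set of class $C^2$ and let $K\subset\rr^{n+1}$ be the open cone over $\Omega$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Omega$ has the $\frac12$-property;
\item[(b)] $\Omega=\{F>0\}$ for a Cartan--M\"unzner polynomial with $m_1=m_2$;
\item[(c)] for every $r>0$, the Euclidean volume $|K\cap B_r(x)|$ is independent of $x\in\partial K$.
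\end{itemize}
\end{theorem}

By the classification of isoparametric hypersurfaces with equal multiplicities (see \cite[Chapter 3]{CR15} and \cite{Mi13}), the boundaries in (b) are the equators, the Clifford hypersurfaces $\sss^m(1/\sqrt2)\times\sss^m(1/\sqrt2)$, and eight exceptional hypersurfaces. These occur for $n=4,7,13,25$ when $g=3$, for $n=5,9$ when $g=4$, and for $n=7,13$ when $g=6$. We do not treat Euclidean domains other than cones.

Two examples explain the hypotheses. First, remove from the cap $\{x_{n+1}>\frac12\}$ any compact smooth region, and add the mirror image of that region in the equator. The initial datum changes by an odd function, so the equator remains stationary isothermic. Thus Theorem \ref{t_main} needs a connected boundary. Second, consider
\[
\Omega=\{(z_1,z_2)\in\sss^3\subset\cc^2:\ \im(z_1^2z_2)>0\}.
\]
A boundary point with non-zero coordinates of arguments $\alpha_1,\alpha_2$ is fixed by the isometry $(z_1,z_2)\mapsto(e^{2i\alpha_1}\bar z_1,e^{2i\alpha_2}\bar z_2)$, which exchanges $\Omega$ with its exterior. Hence $v\equiv\frac12$ on $\partial\Omega$. This boundary is one of Lawson's immersed minimal Klein bottles \cite{La70}, and its principal curvatures are not constant. So regularity cannot be dropped. Moreover, no argument based only on local conditions near a point, such as the short-time expansion of $v$ to all orders, can prove the theorems.

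We use instead the whole of each normal great circle. The surface $G$ extends to a closed hypersurface $\Gamma$ parallel to $\partial\Omega$. We show that a normal geodesic is never tangent to $\Gamma$, and that its mirror image at an oblique crossing is again a normal geodesic. The $j$-th crossings then form a compact exact Lagrangian submanifold of $T^*\Gamma$. Repeated reflection, together with the periodicity of great circles, shows that its intersections with the zero section all have the same action. A known theorem of symplectic topology now forces every crossing to be orthogonal. Finally, $\Gamma$ is algebraic, and we prove that its equation has no non-real zeros along normal geodesics. The real crossings therefore determine this equation, and with it the principal curvatures.

The joint use of algebraic and microlocal arguments for stationary sets goes back to M. Agranovsky and E. T. Quinto \cite{AQ96}. Cancellation of singularities at mirror points is familiar for spherical means in the transversal case; see \cite{SU13}. The regularity step adapts arguments of \cite{MS02,MPS06,MPSS16}, and the sufficiency of the isoparametric condition follows by a standard separation of variables, as in \cite{Sh00}.

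\medskip
\noindent\textbf{Structure of the paper.} Theorem \ref{t_main} is proved in Section \ref{s_main}, in a form which also covers uniformly dense sets with disconnected boundary. Section \ref{s_rest} deduces Theorems \ref{t_dense} and \ref{t_half}. The Appendix contains two known tools, on oscillatory integrals and on exact Lagrangian submanifolds, in the form in which we use them.

\section{Proof of Theorem \ref{t_main}}\label{s_main}

Write $\Sigma=\partial\Omega$. Let $\nu$ be the inward unit normal, $A=-d\nu$ the shape operator, and $\delta$ the signed distance from $\Sigma$, positive in $\Omega$. The Euclidean product $x\cdot y$ is extended bilinearly to $\cc^{n+1}$, and geodesics have unit speed. For $y\in\Sigma$ set
\[
E_r(y)=\cos r\,y+\sin r\,\nu(y),\qquad E_r'(y)=-\sin r\,y+\cos r\,\nu(y).
\]
The differential $dE_r=\cos r\,I-\sin r\,A$ is an endomorphism of $T_y\Sigma\subset\rr^{n+1}$.

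\subsection{Isothermic classes}
For a continuous function $P$ on $[-1,1]$ define
\[
W_P(x)=\int_\Omega P(x\cdot y)\dv(y).
\]
If $P$ is a polynomial, so is $W_P$.

\begin{lemma}\label{l_equiv}
For $x,x'\in\sss^n$ the following are equivalent:
\begin{itemize}
\item[(a)] $v(x,t)=v(x',t)$ for every $t>0$;
\item[(b)] $W_P(x)=W_P(x')$ for every polynomial $P$;
\item[(c)] $|\Omega\cap B_r(x)|=|\Omega\cap B_r(x')|$ for every $r>0$.
\end{itemize}
\end{lemma}
\begin{proof}
The projection onto spherical harmonics of degree $k$ has kernel $Z_k(x\cdot y)$, where $Z_k$ is a polynomial of degree exactly $k$. Thus $v=\sum_k e^{-k(k+n-1)t}W_{Z_k}$, and (a) is equivalent to (b). Both (b) and (c) say that $y\mapsto x\cdot y$ and $y\mapsto x'\cdot y$ have the same distribution on $\Omega$.
\end{proof}

Fix a point $x_0$ of a stationary isothermic surface $G$, and let
\[
\Gamma=\{x\in\sss^n:\ v(x,t)=v(x_0,t)\text{ for all }t>0\}\supset G .
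\]
By (b), $\Gamma$ is a real algebraic set. By (c), $\delta$ takes a constant value $R$ on $\Gamma$. After replacing $\Omega$ with $\sss^n\setminus\overline\Omega$ if necessary, we have $0\le R<\pi$.

We shall need the gradient of $W_P$. Given $e\in T_x\sss^n$, differentiate $W_P$ along the Killing field $y\mapsto(x\cdot y)e-(e\cdot y)x$, whose value at $x$ is $e$. For polynomial $P$ the divergence theorem gives
\begin{equation}\label{gradient}
e\cdot\nabla W_P(x)=\int_\Sigma P(x\cdot y)\,e\cdot b(x,y)\da(y),
\end{equation}
where
\begin{equation}\label{defb}
b(x,y)=(x\cdot y)\,\nu(y)-(x\cdot\nu(y))\,y,\qquad\text{so that}\qquad b(E_r(y),y)=E_r'(y).
\end{equation}

\begin{lemma}\label{l_poly}
There is a real polynomial $f$ with the following properties.
\begin{itemize}
\item[(a)] At some point of $\sss^n$, $f$ vanishes and its spherical gradient does not.
\item[(b)] If $z\in\cc^{n+1}$, $z\cdot z=1$ and $f(z)=0$, then $\int_\Omega P(z\cdot y)\dv(y)=W_P(x_0)$ for every entire function $P$.
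\end{itemize}
In particular, all zeros of $f$ on $\sss^n$ lie in $\Gamma$.
\end{lemma}
\begin{proof}
The ring $\mathcal R=\rr[x_1,\dots,x_{n+1}]/(|x|^2-1)$ is a unique factorization domain. This classical fact follows from Nagata's criterion: $1-x_{n+1}$ is prime because $n\ge2$, and stereographic projection identifies $\mathcal R[(1-x_{n+1})^{-1}]$ with a localization of a polynomial ring.

The algebraic set $\Gamma\ne\sss^n$ contains $G$, so it has an irreducible component of dimension $n-1$. The ideal of this component in $\mathcal R$ is prime of height one, hence generated by a single element $f$. Property (a) holds at a non-singular point of the component \cite[Section 3.3]{BCR98}. For every polynomial $P$, the function $W_P-W_P(x_0)$ is divisible by $f$ in $\mathcal R$. This gives (b) for polynomials, and then for entire functions by Taylor expansion.
\end{proof}

\begin{proposition}\label{p_regular}
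Assume that $\Sigma$ is connected or that $G=\Sigma$. Then
\begin{equation}\label{parallel}
\Sigma\text{ is real analytic, and }E_R\text{ is an embedding of }\Sigma\text{ with image }\Gamma.
\end{equation}
\end{proposition}
\begin{proof}
Call $y\in\Sigma$ \emph{good} if $E_R(y)\in\Gamma$, if $y$ is the only point of $\Sigma$ nearest to $E_R(y)$, and if $J(y):=\det dE_R(y)\ne0$. Let $O$ be the interior in $\Sigma$ of the set of good points.

We begin with an observation for $R>0$. Let $G'\subset\Gamma$ be an analytic hypersurface with unit normal $N$, and let $y\in\Sigma$ be nearest to $x\in G'$. Since $G'$ does not enter $B_R(y)$, we have
\begin{equation}\label{signs}
y=\cos R\,x\pm\sin R\,N(x).
\end{equation}
Suppose that one and the same sign occurs for all such pairs $(x,y)$. Then \eqref{signs} defines an analytic map $Y:G'\to\Sigma$ with $E_R\circ Y=\mathrm{id}$. By the chain rule, $Y(G')$ is an open analytic piece of $\Sigma$ consisting of good points.

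\emph{Step 1: $O$ is non-empty, and the set of good points is closed.} If $R=0$, the good points are those of $\Gamma$, and $G\subset O$. Let $R>0$, so that $\Sigma$ is connected. Then $\{\delta<R\}$ is connected and contains no zero of $f$, so we may assume that $f<0$ there. Take a piece $G'$ of $\{f=0\}$ on which $\nabla f\ne0$, with $N=\nabla f/|\nabla f|$. Only the minus sign can occur in \eqref{signs}. Hence $O\ne\emptyset$.

Now let $x\in\Gamma$ and let $y$ be a nearest point. Parametrize $\Sigma$ near $y$ as a graph $y(w)$ over $w\in T_y\Sigma$. The exterior of $\Omega$ is then parametrized by $E_{-r}(y(w))$, $r>0$, and
\[
x\cdot E_{-r}(y(w))=\cos R-r\sin R-\tfrac12\,w\cdot dE_R(y)w+o(r+|w|^2),
\]
where $dE_R(y)\ge0$. Rescaling $r$ by $s$ and $w$ by $\sqrt s$, we obtain
\[
\lim_{s\to0^+}s^{-\frac{n+1}2}\big|\{y'\notin\Omega:\ x\cdot y'>\cos R-s\}\big|=c(n,R)\sum_{y\text{ nearest to }x}J(y)^{-1/2},
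\]
with $c(n,R)>0$. Both sides are $+\infty$ if some $J(y)$ vanishes; otherwise the nearest points are isolated and the sum is finite. By Lemma \ref{l_equiv} the sum is independent of $x\in\Gamma$. Since good points exist, it equals $J_0^{-1/2}$ for some $J_0>0$. Therefore $y$ is good exactly when $E_R(y)\in\Gamma$ and $J(y)=J_0$. This is a closed condition.

\emph{Step 2: if $y\in\overline O$, then $y\in O$ and $\Sigma$ is analytic near $y$.} The point $y$ is good. Put $x=E_R(y)$ and $e=E_R'(y)$. Then $e\cdot b(x,y)=1$, and $y$ is the only maximum point of $y'\mapsto x\cdot y'$ on $\Sigma$. The right-hand side of \eqref{gradient} is thus positive for a bump function $P$ concentrated at $\cos R$, and hence for some polynomial $P$. Near $x$, the corresponding level set of $W_P$ is a connected analytic hypersurface $G'$ containing all nearby points of $\Gamma$.

Since $y\in\overline O$ and $E_R$ is an embedding near $y$, the set $\Gamma\cap G'$ has interior points in $G'$. By analytic continuation, $G'\subset\Gamma$. If $R=0$, this proves the claim. If $R>0$, the points of $\Sigma$ nearest to points close to $x$ are close to $y$. After shrinking $G'$, only one sign occurs in \eqref{signs}, and the initial observation applies.

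It follows that $O=\Sigma$; when $G=\Sigma$ this was clear from the start. So $\Sigma$ is analytic and $E_R:\Sigma\to\Gamma$ is an injective immersion. It is surjective because each point of $\Gamma$ has a nearest point on $\Sigma$.
\end{proof}

From now on we assume \eqref{parallel}; connectedness of $\Sigma$ is not needed again until the final proof of this section. We orient $\Gamma$ by $N(E_R(y))=E_R'(y)$. Since the functions $W_P$ are constant on $\Gamma$, formula \eqref{gradient} and the Weierstrass theorem give the balance law
\begin{equation}\label{balance}
\int_\Sigma P(x\cdot y)\,e\cdot b(x,y)\da(y)=0\qquad\text{for }x\in\Gamma,\ e\in T_x\Gamma,\ P\in C([-1,1];\cc).
\end{equation}

\subsection{The reflection law}
For $x\in\Gamma$, let $\rho_x$ be the reflection of $\rr^{n+1}$ in the hyperplane $N(x)^\perp$.

\begin{proposition}\label{p_reflection}
Let $\gamma$ be a geodesic orthogonal to $\Sigma$ at $y_1=\gamma(0)$. Suppose that it meets $\Gamma$ at $x_1=\gamma(r)$ and is not orthogonal to $\Gamma$ there. Then $\gamma$ is transversal to $\Gamma$ at $x_1$, and $\rho_{x_1}\circ\gamma$ meets $\Sigma$ orthogonally at time $0$.
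\end{proposition}
\begin{proof}
Write $\rho=\rho_{x_1}$ and $N=N(x_1)$. We claim that
\begin{equation}\label{mirror}
\rho y_1\ne y_1,\qquad\rho y_1\in\Sigma,\qquad x_1\perp T_{\rho y_1}\Sigma .
\end{equation}
This suffices. Indeed, the first relation gives $0\ne y_1\cdot N=-\sin r\,\dot\gamma(r)\cdot N$. So the crossing is transversal and $\sin r\ne0$. The plane of $\rho\circ\gamma$ is then spanned by $\rho y_1$ and $x_1$, which are both orthogonal to $T_{\rho y_1}\Sigma$.

Suppose that \eqref{mirror} fails. For a real parameter $\lambda\ne0$, consider the analytic function
\[
\Phi(x,y)=x\cdot(y-y_1)-\lambda\,x\cdot x_1\qquad\text{on }\Gamma\times\Sigma .
\]
It is critical at $(x_1,y_1)$, because $x_1\perp T_{y_1}\Sigma$. Let $(x_1,y)$ be any critical point with $x_1\cdot y=x_1\cdot y_1$. Then $x_1\perp T_y\Sigma$, and $y-y_1$ is orthogonal to $x_1$ and to $T_{x_1}\Gamma$. Thus $y-y_1$ is parallel to $N$, and $y\in\{y_1,\rho y_1\}$. Since \eqref{mirror} fails, $y=y_1$. In other words,
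\begin{equation}\label{onlycrit}
(x_1,y_1)\text{ is the only critical point of $\Phi$ with }x=x_1,\ x\cdot y=x_1\cdot y_1 .
\end{equation}

The Hessian of $\Phi$ at $(x_1,y_1)$ is
\[
\begin{pmatrix}\lambda I&B\\ B^T&H\end{pmatrix},
\]
where $B:T_{y_1}\Sigma\to T_{x_1}\Gamma$ is the orthogonal projection and $H$ is real symmetric and independent of $\lambda$. Its kernel is isomorphic to that of $\lambda H-B^TB$. A vector in $\ker B$ is orthogonal to $x_1$ and to $T_{x_1}\Gamma$, so $\dim\ker B\le1$. If $(iH-B^TB)w=0$ for a complex vector $w$, then multiplying by $\bar w$ and taking real parts gives $Bw=0$. Hence $\lambda H-B^TB$ has nullity at most one for $\lambda=i$, and therefore for all but finitely many $\lambda$. We fix such a real $\lambda\ne0$.

By \eqref{defb}, $b(x_1,y_1)=\pm\dot\gamma(r)$, which is not orthogonal to $\Gamma$. Choose a smooth tangent field $e$ on $\Gamma$ with $e(x_1)\cdot b(x_1,y_1)>0$. Let $U$ be a neighbourhood of $(x_1,y_1)$ as in Lemma \ref{l_osc}, so small that $e\cdot b>0$ in $U$. Let $\varphi\in C_c^\infty(U)$ be non-negative and equal to $1$ near $(x_1,y_1)$.

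By \eqref{onlycrit} and compactness, there are non-negative smooth bump functions $\beta$ on $\Gamma$ and $\eta$ on $\rr$, positive at $x_1$ and at $x_1\cdot y_1$ respectively, such that the support of $(1-\varphi)\beta(x)\eta(x\cdot y)$ contains no critical point of $\Phi$. Applying \eqref{balance} with $P(s)=e^{i\tau s}\eta(s)$, we find that for every $\tau>0$
\[
\int_\Gamma\int_\Sigma e^{i\tau\Phi(x,y)}\,\beta(x)\,\eta(x\cdot y)\,e(x)\cdot b(x,y)\da(y)\da(x)=0 .
\]
Split this integral by means of $\varphi$ and $1-\varphi$. The second part is $O(\tau^{-\infty})$ by non-stationary phase. The first part is not, by Lemma \ref{l_osc}. This contradiction proves \eqref{mirror}.
\end{proof}

\subsection{All crossings are orthogonal}
Let $\cN$ be the set of geodesics $\gamma:\rr\to\sss^n$ which meet $\Gamma$ orthogonally at time $0$. Its elements are
\[
\gamma(r)=E_{R+\epsilon r}(y),\qquad y\in\Sigma,\quad\epsilon=\pm1,
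\]
so $\cN$ is a compact analytic manifold of dimension $n-1$. Such a $\gamma$ meets $\Sigma$ orthogonally at time $-\epsilon R$. By Proposition \ref{p_reflection}, all its intersections with $\Gamma$ are transversal. By the implicit function theorem and compactness, the crossing times
\[
\dots<r_{-1}(\gamma)<r_0(\gamma)=0<r_1(\gamma)<\dots
\]
are analytic functions on $\cN$. On each connected component $C$ of $\cN$ there is an integer $m\ge1$ such that $r_{j+m}=r_j+2\pi$ for all $j$. Consequently,
\begin{equation}\label{bounded}
|r_j(\gamma_1)-r_j(\gamma_2)|\le2\pi\qquad\text{for all }j\in\mathbb Z\text{ and }\gamma_1,\gamma_2\in C.
\end{equation}

We call a pair $(C,j)$ a \emph{branch}. Put $q_j(\gamma)=\gamma(r_j(\gamma))$, and let $\xi_j(\gamma)\in T^*_{q_j(\gamma)}\Gamma$ be the covector $e\mapsto e\cdot\dot\gamma(r_j(\gamma))$. Thus $\xi_j(\gamma)=0$ means that the $j$-th crossing is orthogonal. The branch is \emph{oblique} if $\xi_j\not\equiv0$ on $C$.

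\begin{lemma}\label{l_lagrangian}
The map $(q_j,\xi_j):C\to T^*\Gamma$ is an embedding, and it pulls the Liouville form back to $dr_j$. In particular, $r_j$ is constant on $C$ if the branch is not oblique.
\end{lemma}
\begin{proof}
A variation of $\gamma$ in $\cN$ has a Jacobi field orthogonal to $\dot\gamma$. The corresponding variation of $q_j$ is the value of this field plus $\dot\gamma(r_j)\,dr_j$. Hence $\xi_j(dq_j)=dr_j$.

By transversality, $|\xi_j|<1$ and the sign of $\dot\gamma(r_j)\cdot N$ is constant on $C$. So the velocity $\dot\gamma(r_j)$ is a smooth function of $(q_j,\xi_j)$. Starting from this velocity and counting $|j|$ crossings in the appropriate direction, we recover $(\gamma(0),\dot\gamma(0))$. Since all these crossings are transversal, this rule defines a smooth map from a neighbourhood of the image to the unit tangent bundle of $\sss^n$. It is a left inverse of $(q_j,\xi_j)$, which is therefore an embedding.
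\end{proof}

\begin{lemma}\label{l_action}
On an oblique branch $(C,j)$, the function $r_j$ takes at most one value on the set $\{\gamma\in C:\xi_j(\gamma)=0\}$.
\end{lemma}
\begin{proof}
By analyticity, $\{\xi_j\ne0\}$ is dense in $C$. By Proposition \ref{p_reflection} and continuity, for \emph{every} $\gamma\in C$ the geodesic $\rho_{q_j(\gamma)}\circ\gamma$ meets $\Sigma$ orthogonally at time $-\epsilon R$. Its velocity there is $\epsilon'\nu$, with a sign $\epsilon'$ which is constant on $C$. With $c=(\epsilon'-\epsilon)R$, the formula
\[
(\iota\gamma)(r)=\rho_{q_j(\gamma)}\gamma(r+c)
\]
therefore defines a continuous map from $C$ into a component $C'$ of $\cN$. At time $r_j(\gamma)-c$, the geodesic $\iota\gamma$ crosses $\Gamma$ at $q_j(\gamma)$ with the same tangential velocity as $\gamma$. The number $j'$ of this crossing is locally constant, hence constant. So
\[
r_{j'}(\iota\gamma)=r_j(\gamma)-c,\qquad\xi_{j'}(\iota\gamma)=\xi_j(\gamma),
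\]
and $(C',j')$ is oblique.

Now let $\gamma\in C$ satisfy $\xi_j(\gamma)=0$, and put $\ell=r_j(\gamma)$. The shifted geodesic $\hat\gamma=\gamma(\,\cdot+\ell)$ lies in a component $\hat C$ of $\cN$. This component depends only on $(C,j)$, because it is determined by the component of $\Gamma$ containing $q_j(C)$ and by the sign of $\dot\gamma(r_j)\cdot N$. At an orthogonal crossing the reflection reverses the geodesic, so
\[
(\iota\gamma)(r)=\gamma(2\ell-c-r)=\hat\gamma(\ell-c-r).
\]
Between the times $0$ and $\ell-c$, the geodesics $\iota\gamma$ and $\hat\gamma$ thus run over the same arc in opposite directions. Counting the crossings on this arc gives
\begin{equation}\label{successor}
r_{j'}(\hat\gamma)=\ell-c,\qquad\xi_{j'}(\hat\gamma)=0 .
\end{equation}

The branch $(\hat C,j')$ is again oblique. Otherwise all geodesics of $\hat C$ would cross $\Gamma$ orthogonally at time $\ell-c$, by Lemma \ref{l_lagrangian}. Then $\sigma\mapsto\sigma(\ell-c-\cdot\,)$ would be a continuous injection of $\hat C$ into $\cN$. By invariance of domain its image would be a component, namely $C'$, since it contains $\iota\gamma$. All geodesics of $C'$ would then cross $\Gamma$ orthogonally at time $\ell-c$. The number of this crossing is constant on $C'$, and equals $j'$ at $\iota\gamma$. This is impossible, because $(C',j')$ is oblique.

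We may therefore repeat the construction with $(\hat C,j')$ and $\hat\gamma$, and continue indefinitely. The successive branches and constants depend only on $(C,j)$. By \eqref{successor} we have $r_{j+j'}(\gamma)=2\ell-c$, and by induction
\[
r_{j_k}(\gamma)=k\ell-c_k\qquad\text{for every }k\ge1,
\]
where $j_k\in\mathbb Z$ and $c_k\in\rr$ do not depend on $\gamma$. If $\ell_1,\ell_2$ are two values of $r_j$ on $\{\xi_j=0\}$, then \eqref{bounded} gives $k|\ell_1-\ell_2|\le2\pi$ for every $k$. Hence $\ell_1=\ell_2$.
\end{proof}

\begin{proposition}\label{p_orthogonal}
For each component $\Sigma_1$ of $\Sigma$ there is a $2\pi$-periodic set $T\subset\rr$, finite modulo $2\pi$, such that
\[
\{r\in\rr:\ E_r(y)\in\Gamma\}=T\qquad\text{for every }y\in\Sigma_1 .
\]
Moreover, $dE_r$ is invertible on $\Sigma_1$ for every $r\in T$.
\end{proposition}
\begin{proof}
Suppose that a branch $(C,j)$ is oblique. By Lemma \ref{l_lagrangian}, its image is a compact connected exact Lagrangian submanifold of the cotangent bundle of a component of $\Gamma$, with primitive $r_j$. By Lemma \ref{l_action} and Theorem \ref{t_symplectic}, this submanifold is the zero section, which is a contradiction.

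So all crossings are orthogonal, and the functions $r_j$ are locally constant. For $r\in T$ we have $E_r'(y)=\pm N(E_r(y))$, with a fixed sign. Hence $y=\cos r\,E_r(y)\mp\sin r\,N(E_r(y))$, and $E_r$ has a smooth left inverse.
\end{proof}

\subsection{Complex normal geodesics}
The formula for $E_r(y)$ makes sense for complex $r$, and gives points $z$ with $z\cdot z=1$. Let $f$ be the polynomial of Lemma \ref{l_poly}.

\begin{proposition}\label{p_real}
For every $y_1\in\Sigma$, all zeros of the entire function $\zeta\mapsto f(E_\zeta(y_1))$ are real.
\end{proposition}
\begin{proof}
Suppose that $\zeta=r+is$ is a zero with $s\ne0$. Since $f$ is real, we may take $s>0$. Put $z=E_\zeta(y_1)$, $\nu_1=\nu(y_1)$, $\omega=i/\sin\zeta$ and $\mu=i\cot\zeta$. Then $\omega z=\mu y_1+i\nu_1$, and
\begin{equation}\label{gap}
\re\mu=\frac{\sinh s\cosh s}{|\sin\zeta|^2}>\frac{\sinh s\,|\cos r|}{|\sin\zeta|^2}=|\re\omega| .
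\end{equation}
Define
\[
\Psi(y)=\mu\,(y_1\cdot y-1)+i\,\nu_1\cdot y,\qquad I(\tau)=\int_\Omega e^{\tau\Psi}\dv .
\]
By Lemma \ref{l_poly}(b), $I(\tau)=e^{-\tau\mu}\int_\Omega e^{\tau\omega\,x_0\cdot y}\dv(y)$. By \eqref{gap}, $I(\tau)$ decays exponentially as $\tau\to+\infty$.

We now compute $I(\tau)$ directly. We have $\re\Psi=-\frac12(\re\mu)|y-y_1|^2$, and $d\Psi(\nu_1)=i$ at $y_1$. Choose a smooth complex vector field $V$ on $\sss^n$ with $V(y_1)=-i\nu_1$ and $d\Psi(V)=1$ near $y_1$. The divergence theorem for $e^{\tau\Psi}V$ gives
\[
\tau I(\tau)=-\int_\Sigma e^{\tau\Psi}\,V\cdot\nu\da+O(\tau^{-n/2}).
\]
Let $\kappa_1,\dots,\kappa_{n-1}$ be the principal curvatures at $y_1$. In principal coordinates $w$ on $\Sigma$,
\[
\Psi=-\tfrac12\sum_j(\mu-i\kappa_j)w_j^2+O(|w|^3).
\]
Rescaling $w$ by $\tau^{-1/2}$ and using dominated convergence, we obtain
\[
\lim_{\tau\to+\infty}\tau^{\frac{n+1}2}I(\tau)=i\prod_{j=1}^{n-1}\Big(\frac{2\pi}{\mu-i\kappa_j}\Big)^{1/2}\ne0 .
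\]
This contradicts the exponential decay.
\end{proof}

\subsection{Proof of Theorem \ref{t_main}}
The last two propositions combine as follows.

\begin{proposition}\label{p_isop}
Every component $\Sigma_1$ of $\Sigma$ is isoparametric.
\end{proposition}
\begin{proof}
For $y\in\Sigma_1$, the function $r\mapsto f(E_r(y))$ is a real trigonometric polynomial. These polynomials do not all vanish identically, since $f$ is not constant on any open subset of $\sss^n$. Let $d$ be their largest degree, and let $U\subset\Sigma_1$ be a non-empty connected open set on which it is attained.

For $y\in U$, the function $e^{idr}f(E_r(y))$ is a polynomial in $e^{ir}$ of degree $2d$ with non-zero constant term. By Proposition \ref{p_real}, Lemma \ref{l_poly} and Proposition \ref{p_orthogonal}, its roots belong to the finite set $\{e^{ir}:r\in T\}$. Counted with multiplicity, they depend continuously on $y$, so they are constant. Therefore
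\begin{equation}\label{product}
f(E_r(y))=\alpha(y)\,p(r)\qquad\text{for }y\in U,\ r\in\rr,
\end{equation}
where $\alpha$ is smooth and nowhere zero, and $p$ is a real trigonometric polynomial whose zeros lie in $T$.

Let $w\in T_y\Sigma$ be a principal direction, with principal curvature $\cot\theta$, $0<\theta<\pi$. Then $dE_\theta(y)w=0$. By Proposition \ref{p_orthogonal}, $\theta\notin T$, so $p(\theta)\ne0$. Differentiating \eqref{product} along $w$, with $r$ fixed and equal to $\theta$, gives $d\alpha(w)=0$. Principal directions span $T_y\Sigma$, so $\alpha$ is constant. We normalize $\alpha=1$. Then $p$ is not constant.

For $r$ outside a discrete set, $dE_r(y)$ maps $T_y\Sigma$ onto itself. By \eqref{product} and continuity, it follows that
\[
\nabla f(E_r(y))=p'(r)\,E_r'(y)\qquad\text{for all }y\in U,\ r\in\rr .
\]
We differentiate this identity along $w$, again with $r=\theta$. The left-hand side gives $0$, and the right-hand side gives $-p'(\theta)w/\sin\theta$. So $\theta$ is one of the finitely many zeros of $p'$ in $(0,\pi)$. The principal curvatures are therefore constant on $U$. Since the characteristic polynomial of $A$ has analytic coefficients, they are constant on $\Sigma_1$.
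\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
Necessity follows from Propositions \ref{p_regular} and \ref{p_isop}.

For the converse, let $F$ be a Cartan--M\"unzner polynomial. By \eqref{CM},
\begin{equation}\label{radial}
\Delta(\phi\circ F)=g^2(\mathcal L\phi)\circ F,\qquad\mathcal L\phi=(1-s^2)\phi''+\big(D-(M+1)s\big)\phi' .
\end{equation}
For each $k\ge0$ there is a unique monic polynomial $\phi_k$ of degree $k$ with $\mathcal L\phi_k=-k(k+M)\phi_k$. The eigenfunctions $\phi_k\circ F$ form an orthogonal basis of the square integrable functions of $F$. Hence, whenever $\chi_\Omega$ is a function of $F$,
\begin{equation}\label{expansion}
v=\sum_{k\ge0}a_k\,e^{-g^2k(k+M)t}\,\phi_k\circ F,\qquad a_k=\frac{\int_\Omega\phi_k\circ F\dv}{\|\phi_k\circ F\|_{L^2}^2}.
\end{equation}
In particular, if $\Sigma$ is a leaf, then every leaf is stationary isothermic. Finally, $\delta$ is constant on any stationary isothermic surface, which is therefore an open subset of a leaf.
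\end{proof}

\section{Proofs of Theorems \ref{t_dense} and \ref{t_half}}\label{s_rest}

We use two elementary facts. The first is the classical expansion
\begin{equation}\label{smallballs}
|\Omega\cap B_r(y)|=\tfrac12|B_r(y)|-c_n\tr A(y)\,r^{n+1}+o(r^{n+1})\qquad\text{as }r\to0,
\end{equation}
where $y\in\Sigma$ and $c_n>0$. It is obtained by writing $\Sigma$ as a graph in normal coordinates. The second follows from \eqref{CM}: with respect to $\nabla F/|\nabla F|$, the shape operator of the leaf $\{F=s\}$ has trace
\[
h(s)=\frac{g\,(Ms-D)}{\sqrt{1-s^2}} .
\]
Since $|D|<M$, the function $h$ is strictly increasing.

\subsection{Proof of Theorem \ref{t_dense}}
The sets in (i) are uniformly dense by \eqref{expansion}. If $D=0$, then \eqref{radial} is invariant under $s\mapsto-s$. For the sets in (ii), $v$ is therefore an even function of $F$, so they are uniformly dense as well.

Conversely, let $\Omega$ be uniformly dense. Then \eqref{parallel} holds with $R=0$ and $\Gamma=\Sigma$. By Proposition \ref{p_isop}, a component $\Sigma_1$ is a leaf of some $F$. Its normal geodesics cover $\sss^n$, so Proposition \ref{p_orthogonal} gives $\Sigma=\bigcup_{r\in T}E_r(\Sigma_1)$. Thus $\Sigma$ is a finite union of leaves $\{F=s_i\}$, with $s_1<s_2<\cdots$.

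The inward normal on consecutive leaves is alternately $\pm\nabla F/|\nabla F|$, and $\tr A$ is constant on $\Sigma$ by \eqref{smallballs}. Hence $h(s_{i+1})=-h(s_i)$. Since $h$ is injective, there are at most two leaves. One leaf gives (i). If there are two, we may assume that $\Omega=\{s_1<F<s_2\}$. It is enough to prove that $D=0$, because then $h$ is odd and $s_1=-s_2$.

Suppose that $D\ne0$. Put $w_i=\int_{\{F=s_i\}}|\nabla F|\da>0$. For $k\ge1$, the divergence theorem shows that $a_k$ is a non-zero multiple of $w_2\phi_k'(s_2)-w_1\phi_k'(s_1)$. By \eqref{expansion}, uniform density means that
\begin{equation}\label{twoleaves}
\big(w_2\phi_k'(s_2)-w_1\phi_k'(s_1)\big)\big(\phi_k(s_2)-\phi_k(s_1)\big)=0\qquad\text{for all }k\ge1 .
\end{equation}
From $\mathcal Ls^k=-k(k+M)s^k+kDs^{k-1}+k(k-1)s^{k-2}$ we compute
\begin{gather*}
\phi_1=s-\frac D{M+1},\qquad\phi_2=s^2-\frac{2D}{M+3}\,s+\text{const},\\
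\phi_3=s^3-\frac{3D}{M+5}\,s^2-\frac3{M+4}\Big(1-\frac{D^2}{M+5}\Big)s+\text{const}.
\end{gather*}
For $k=1$, equation \eqref{twoleaves} gives $w_1=w_2$. For $k=2$ it then gives
\begin{equation}\label{sum}
s_1+s_2=\frac{2D}{M+3}.
\end{equation}
For $k=3$, the first factor vanishes only if $s_1+s_2=2D/(M+5)$, which is excluded. So $\phi_3(s_1)=\phi_3(s_2)$, and by \eqref{sum}
\begin{equation}\label{prod1}
s_1s_2=\frac{4D^2}{(M+3)^2}-\frac{3D^2}{(M+3)(M+4)}-\frac3{M+4}.
\end{equation}

On the other hand, $h(s_1)^2=h(s_2)^2$. Hence $s_1,s_2$ are the two roots of $(Ms-D)^2=c\,(1-s^2)$ for some $c\ge0$. Their sum is $2MD/(M^2+c)$, so $c=3M$ by \eqref{sum}, and
\begin{equation}\label{prod2}
s_1s_2=\frac{D^2-3M}{M(M+3)}.
\end{equation}
Equating \eqref{prod1} and \eqref{prod2} yields $4D^2=M(M+3)$, that is,
\[
(2M+3)^2-(4D)^2=9 .
\]
Here $2M+3$ and $4D\ne0$ are integers. Hence $2M+3=5$ and $|4D|=4$. This gives $|D|=M$, a contradiction.\qed

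\subsection{Proof of Theorem \ref{t_half}}
By the proof of Lemma \ref{l_equiv}, applied to $\chi_\Omega-\frac12$, the $\frac12$-property is equivalent to the bisection of all geodesic balls centred on $\Sigma$, and also to
\begin{equation}\label{moments}
\int_{\sss^n}\big(\chi_\Omega(y)-\tfrac12\big)(x\cdot y)^k\dv(y)=0\qquad\text{for all }x\in\Sigma,\ k\ge0 .
\end{equation}

Assume (a). Then $\tr A=0$ by \eqref{smallballs}. By Theorem \ref{t_dense} and the monotonicity of $h$, the boundary is the single leaf $\{F=s\}$ with $s=D/M$. The divergence theorem gives $a_1\ne0$ in \eqref{expansion}. Since $v$ is independent of $t$ on $\Sigma$, we get $\phi_1(s)=0$, that is, $s=D/(M+1)$. Thus $D=s=0$, and (b) holds after changing the sign of $F$ if necessary. Conversely, under (b) the function $v-\frac12$ is an odd function of $F$, which gives (a).

Assume (c). By homogeneity, the density $|K\cap B_r(x)|/|B_r(x)|$ on $\partial K$ is independent of $r$ as well, so it equals $\frac12$. It follows that
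\[
\int_{\rr^{n+1}}\big(\chi_K(y)-\tfrac12\big)\,e^{-|y|^2+2\lambda\,x\cdot y}\,dy=0\qquad\text{for }x\in\Sigma,\ \lambda>0,
\]
because the exponential is radial about $\lambda x\in\partial K$. Expanding in powers of $\lambda$ and using polar coordinates, we obtain \eqref{moments}, hence (a). Conversely, a Euclidean ball centred at $\lambda x$, with $x\in\Sigma$ and $\lambda\ge0$, meets each sphere about the origin in a cap centred on the ray through $x$. Under (a) all these caps are bisected by $\partial K$, and (c) follows.\qed

\appendix
\section{Oscillatory integrals and exact Lagrangian submanifolds}

The first tool says that a critical point of corank at most one always contributes to an oscillatory integral. For the method of stationary phase we refer to \cite[Section 7.7]{Ho90}.

\begin{lemma}\label{l_osc}
Let $\Phi$ be real valued and analytic near $0\in\rr^d$. Assume that $d\Phi(0)=0$ and that the Hessian at $0$ has nullity at most one. Then $0$ has a neighbourhood $U$ with the following property: if $\alpha\in C_c^\infty(U)$, $\alpha\ge0$ and $\alpha(0)>0$, then $\int e^{i\tau\Phi}\alpha$ is not $O(\tau^{-\infty})$ as $\tau\to+\infty$.
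\end{lemma}
\begin{proof}
If the Hessian is invertible, this is the stationary phase formula. Otherwise, the analytic Morse lemma with a parameter gives coordinates $(w,s)\in\rr^{d-1}\times\rr$ in which
\[
\Phi=\Phi(0)+Q(w)+\epsilon s^m,
\]
where $Q$ is a non-degenerate quadratic form, $\epsilon\in\{0,\pm1\}$ and $m\ge3$. We absorb the Jacobian into $\alpha$. Stationary phase in $w$ shows that the integral equals
\[
c\,e^{i\tau\Phi(0)}\,\tau^{-\frac{d-1}2}\Big(\int_\rr e^{i\tau\epsilon s^m}\alpha(0,s)\,ds+O(\tau^{-1})\Big),\qquad c\ne0 .
\]
If $\epsilon=0$, the remaining integral is a positive constant. If $\epsilon=\pm1$, it is asymptotic to $\tau^{-1/m}\alpha(0)\int_\rr e^{i\epsilon s^m}ds$. The last factor is a positive multiple of $e^{i\epsilon\pi/(2m)}$ for even $m$, and of $\cos\frac\pi{2m}$ for odd $m$. In both cases it is non-zero.
\end{proof}

The second tool is a form of the non-degeneracy of the spectral distance. That distance was introduced by C. Viterbo \cite{Vi92} and was later extended to all compact exact Lagrangian submanifolds; see \cite[Section 1]{AGHIV23} for the history.

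\begin{theorem}\label{t_symplectic}
Let $X$ be a closed connected manifold and let $L\subset T^*X$ be a closed connected embedded Lagrangian submanifold on which the Liouville form equals $du$. If $u$ takes at most one value on the intersection of $L$ with the zero section, then $L$ is the zero section.
\end{theorem}

For the reader's convenience we derive it from the following theorem of S. Guillermou \cite{Gu23}; see also \cite[Section 2.2]{AGHIV23}. Let $\kk=\mathbb Z/2\mathbb Z$. \emph{There is an object $\mathcal F$ of the derived category of sheaves of $\kk$-vector spaces on $X\times\rr$ whose microsupport, outside the zero section, is
\[
\{(x,-u(x,\xi);\tau\xi,\tau):\ (x,\xi)\in L,\ \tau>0\},
\]
and which, for some $a>0$, is zero on $X\times(-\infty,-a)$ and is the constant sheaf $\kk$ on $X\times(a,+\infty)$.}

\begin{proof}[Proof of Theorem \ref{t_symplectic}]
Normalize $u$ to vanish on the intersection of $L$ with the zero section, and let $p:X\times\rr\to\rr$ be the projection. By the estimate for proper direct images \cite[Proposition 5.4.4]{KS90}, the microsupport of $Rp_*\mathcal F$ outside the zero section lies in $\{(0;\tau):\tau>0\}$. Since $Rp_*\mathcal F$ vanishes near $-\infty$, it is isomorphic to $H^*(X;\kk)\otimes\kk_{[0,\infty)}$. Put
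\[
\mathcal G=\kk_{X\times[0,\infty)}\simeq p^{-1}\kk_{[0,\infty)}\simeq p^!\kk_{[0,\infty)}[-\dim X].
\]
Restriction to $(a,+\infty)$ is bijective on morphisms between shifts of $\kk_{[0,\infty)}$. By the adjunctions $(p^{-1},Rp_*)$ and $(Rp_!,p^!)$, with $Rp_!=Rp_*$, restriction to $X\times(a,+\infty)$ is therefore bijective on $\operatorname{Hom}(\mathcal G,\mathcal F)$ and on $\operatorname{Hom}(\mathcal F,\mathcal G)$.

On this open set $\mathcal F$ and $\mathcal G$ are isomorphic. An isomorphism and its inverse thus extend to morphisms $\mathcal G\to\mathcal F\to\mathcal G$. Their composition is a non-zero element of $\operatorname{End}(\mathcal G)=\kk$, so $\mathcal G$ is a direct summand of $\mathcal F$. The microsupport of $\mathcal G$ is then contained in that of $\mathcal F$, which means that $L$ contains the zero section. Since $L$ is connected and has the same dimension, the two coincide.
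\end{proof}

\end{document}
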